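\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}{\operatorname{cl}}

\title[Homomorphisms whose domains have small diameter]{Graph homomorphisms whose domains have small diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

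\subjclass[2020]{Primary 05C15; Secondary 05C85, 57M10, 68Q25}
\keywords{graph homomorphism; diameter; odd cycle; square-free graph; universal covering; $3$-coloring}

\begin{document}

\begin{abstract}
The $H$-coloring problem asks whether a given graph has a homomorphism to a fixed graph $H$. For the cycle $H=C_{2k+1}$ and inputs of diameter at most $d$, its complexity was left open in the range $k+2\le d\le 2k+1$. We show that the problem is solvable in polynomial time for $d\le 2k-1$ and is NP-complete for $d\ge 2k+1$. The same holds for every $H$ of odd girth $2k+1$ without even cycles of length at most $4k$. The algorithm comes from lifting homomorphisms to universal coverings. For $k=1$, the remaining value $d=2k$ is the well-known problem of $3$-coloring graphs of diameter two. We solve it in time $2^{O(\log^3 n)}$, and we do so for every square-free codomain.
\end{abstract}

\maketitle

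\section{Introduction}

\subsection{Background and the main results}

An \emph{$H$-coloring} of a graph $G$ is a graph homomorphism from $G$ to $H$. By the theorem of Hell and Ne\v{s}et\v{r}il \cite{HN}, deciding whether a given graph has an $H$-coloring is NP-complete whenever the fixed simple graph $H$ is not bipartite. It is natural to ask how much of this hardness survives when the input has small diameter. For complete graphs with at least four vertices all of it survives, since one may add to the input a vertex adjacent to every other vertex. This trick is not available for odd cycles, and there the question is delicate.

For $H=C_3$, Mertzios and Spirakis \cite{MS} proved NP-completeness for diameter three. For diameter two they gave an algorithm with running time $2^{O(\sqrt{n\log n})}$, where $n$ is the number of vertices. D\k{e}bski, Piecyk and Rz\k{a}\.zewski \cite{DPR} improved this to $2^{O(n^{1/3}\log^2 n)}$, which is the best bound we are aware of. Neither bound excludes NP-completeness, and the complexity of this case is a well-known open problem. For longer odd cycles, the following is known.

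\begin{theorem}[Piecyk \cite{Piecyk}] \label{theorem Piecyk}
Let $k\ge2$. The $C_{2k+1}$-coloring problem is solvable in polynomial time for graphs of diameter at most $k+1$, and is NP-complete for graphs of diameter at most $2k+2$.
\end{theorem}

The same paper gives subexponential algorithms for diameter $k+2$. Thus for $k$ values of the diameter, from $k+2$ to $2k+1$, neither a polynomial algorithm nor NP-completeness was available. We decide all of these values except $2k$, and for a larger class of codomains.

For $k\ge1$, let $\HH_k$ be the class of finite graphs whose shortest odd cycle has length $2k+1$ and which have no even cycle of length at most $4k$. It contains $C_{2k+1}$, and it contains graphs of arbitrarily large chromatic number. The members of $\HH_1$ are the square-free graphs containing a triangle.

\begin{theorem} \label{theorem main}
Let $k\ge1$ and $H\in\HH_k$. For graphs of diameter at most $d$, the $H$-coloring problem is
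\begin{enumerate}[(1)]
\item solvable in polynomial time if $d\le 2k-1$;
\item NP-complete if $d\ge 2k+1$.
\end{enumerate}
\end{theorem}

Our second result concerns the borderline $d=2k$ for $k=1$.

\begin{theorem} \label{theorem two}
Let $H$ be a finite square-free graph. For $n$-vertex graphs of diameter at most two, the list $H$-coloring problem is solvable in time $2^{O(\log^3 n)}$.
\end{theorem}

In particular, $3$-coloring graphs of diameter two is not NP-hard, unless every problem in NP is solvable in quasi-polynomial time.

\begin{remark} \label{remark left}
Two questions remain. We do not obtain a polynomial algorithm in Theorem~\ref{theorem two}, and we do not determine the complexity for $d=2k$ when $k\ge2$.
\end{remark}

\subsection{Lifting to the universal covering}

The proof of Theorem~\ref{theorem main}(1) rests on the method by which Matsushita \cite{Matsushita} determined the homotopy types of Hom complexes with square-free codomains. (That result was obtained independently by Fujii, Kimura and Nozaki \cite{FKN}. Coverings had been used before in the work of Wrochna \cite{Wrochna} on reconfiguration, and of Tardif and Wrochna \cite{TW} on multiplicativity.) Matsushita lifts a homomorphism $f\colon G\to H$ to a map $\tf\colon\tG\to\tH$ between universal $2$-coverings, which is equivariant along a homomorphism $\rho$ of $2$-fundamental groups. When $\tH$ is a tree, the equivariant maps can be pushed monotonically, two steps at a time, and they form contractible families. So the essential information is carried by the group homomorphism.

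We use the same separation for the existence problem, with the $r$-fundamental group $\pi_1^r(G)$ of \cite{MatsushitaJMSUT} for $r=2k$. Let $H$ be an odd cycle. Once $\rho$ is given, monotone pushing decides whether an equivariant map exists. The difficulty is that there may be exponentially many candidates for $\rho$. The next theorem removes this difficulty for small diameter.

\begin{theorem} \label{theorem rank}
Let $G$ be a finite graph of diameter at most $r-1$. Then the vector space of group homomorphisms $\pi_1^r(G)\to\RR$ has dimension at most one. In particular, every free quotient of $\pi_1^r(G)$ is cyclic.
\end{theorem}

This is sharp for $r=2k$. A bouquet of $s\ge2$ cycles of length $2k+1$ has diameter $r$, and its $r$-fundamental group is free of rank $s$. To prove the theorem we color a torus by the parities of distances. The argument is a relative of the Hex theorem \cite{Gale} and of Farber's cup-length bound for topological complexity \cite{Farber}.

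\subsection{Larger diameters}

For $d\ge2k$ the group can be large, and our other two proofs are combinatorial. The reduction for Theorem~\ref{theorem main}(2) arranges paths in rows and columns and joins each row by a complete bipartite graph. This pattern is adapted from the construction in \cite{MS} for $k=1$.

For Theorem~\ref{theorem two}, we show that in a graph of diameter two only logarithmically many vertices can each have a free choice among three colors without a common neighbor. We then branch so that the number of such free sets decreases geometrically. Counting shattered sets goes back to Pajor's proof of the Sauer--Shelah lemma \cite{Pajor}. Using their number as a potential is an idea we take from Alon, Hanneke, Holzman and Moran \cite{AHHM}.

Section~\ref{section preliminaries} fixes the terminology. Theorem~\ref{theorem rank} is proved in Section~\ref{section group}, and the two parts of Theorem~\ref{theorem main} in Sections~\ref{section equivariant} and~\ref{section hardness}. Section~\ref{section two} contains the proof of Theorem~\ref{theorem two} and can be read on its own.

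\section{Preliminaries} \label{section preliminaries}

\subsection{Graphs}

Graphs are simple, and they are finite unless they are coverings. We write $x\sim y$ for adjacency and $N(x)$ for the set of neighbors of $x$. An \emph{arc} is an ordered pair $(x,y)$ with $x\sim y$. The cycle $C_m$ has vertex set $\ZZ/m$ and the infinite path $\LL$ has vertex set $\ZZ$. In both, $i$ is adjacent to $i\pm1$. A graph is \emph{square-free} if it has no subgraph $C_4$, that is, if any two distinct vertices have at most one common neighbor.

For a walk $W$, we write $|W|$ for its length and $W^{-1}$ for its reverse. Walks are concatenated from left to right. A \emph{backtrack} is a subwalk $(x,y,x)$.

In the \emph{list $H$-coloring problem}, every vertex $x$ of the input $G$ comes with a list $L(x)\subset V(H)$. We ask for a homomorphism $f\colon G\to H$ with $f(x)\in L(x)$ for all $x$.

\subsection{$r$-fundamental groups}

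Let $G$ be a connected graph with a base vertex $o$. The closed walks at $o$, modulo backtracks, form the free group $\pi_1(G,o)$. A closed walk at any vertex determines a conjugacy class in this group.

\begin{definition}[see \cite{MatsushitaJMSUT}]
Let $N_r$ be the normal subgroup of $\pi_1(G,o)$ generated by the classes of the closed walks of even length at most $2r$. The \emph{$r$-fundamental group} of $G$ is $\pi_1^r(G)=\pi_1(G,o)/N_r$. The covering graph $\tG\to G$ corresponding to $N_r$ is the \emph{universal $r$-covering}.
\end{definition}

The group $\pi_1^r(G)$ acts freely on $\tG$ with quotient $G$. The parity of the length of a walk is well defined on this group, so we may speak of even and odd elements.

\subsection{Codomains without short even cycles}

\begin{lemma} \label{lemma short}
Let $H\in\HH_k$. Every closed walk in $H$ of even length at most $4k$ is null-homotopic.
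\end{lemma}

\begin{proof}
Delete backtracks cyclically as long as possible. Suppose that a closed walk $W$ of positive length remains. Its length is even and at most $4k$, so $W$ is not a cycle. Hence $W$ splits at a repeated vertex into two closed walks of positive length without backtracks. Each of them contains a cycle. These cycles have length at most $4k$, so they are odd and have length at least $2k+1$. Thus $|W|\ge4k+2$, a contradiction.
\end{proof}

Together with the lifting criterion \cite[Proposition 1.33]{Hatcher}, this gives the following.

\begin{lemma} \label{lemma lift}
Let $H\in\HH_k$, let $G$ be connected, and let $f\colon G\to H$ be a homomorphism. Let $\tG$ be the universal $2k$-covering of $G$, and let $\tH$ be the universal covering tree of the component of $H$ containing $f(o)$. Then $f$ induces a parity-preserving group homomorphism $\rho_f\colon\pi_1^{2k}(G)\to\pi_1(H,f(o))$, and $f$ lifts to a graph homomorphism $\tf\colon\tG\to\tH$ such that
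\[ \tf(\gamma \tilde x)=\rho_f(\gamma)\tf(\tilde x) \qquad (\gamma\in\pi_1^{2k}(G),\ \tilde x\in V(\tG)).\]
\end{lemma}

For $H=C_m$ with $m=2k+1$, we have $\tH=\LL$. We then regard $\rho_f(\gamma)$ as an integer, which acts on $\LL$ as the translation by $m\rho_f(\gamma)$.

\subsection{Notation and conventions} \label{subsection notation}

In Sections~\ref{section group} and~\ref{section equivariant}, $G$ is a connected graph with $n$ vertices and diameter at most $d$. We fix a breadth-first search tree $T$ rooted at $o$. Let $T_x$ be the path in $T$ from $o$ to $x$, and put $\delta(x)=|T_x|=\dist(o,x)$. For an arc $(x,y)$, put
\[ Z_{xy}=T_x\cdot(x,y)\cdot T_y^{-1}.\]
This is a closed walk of length $\delta(x)+\delta(y)+1\le2d+1$.

A \emph{cochain} is a real function $\alpha$ on the arcs of $G$ with $\alpha(y,x)=-\alpha(x,y)$. For a walk $W$, let $\alpha(W)$ be the sum of $\alpha$ along $W$. Group homomorphisms $\rho\colon\pi_1(G,o)\to\RR$ correspond bijectively to cochains $\alpha$ vanishing on the arcs of $T$, by $\alpha(x,y)=\rho(Z_{xy})$. For every closed walk $W$, the number $\alpha(W)$ is then the value of $\rho$ on the conjugacy class of $W$.

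\section{Fundamental group of a graph of small diameter} \label{section group}

In this section we prove Theorem~\ref{theorem rank}. For the sake of the algorithm, we use only polynomially many of the relations of $\pi_1^r(G)$.

For each ordered pair $x,y$ of vertices, choose a shortest path $P_{xy}$ from $x$ to $y$. Suppose that $x'$ is equal or adjacent to $x$, and that $y'$ is equal or adjacent to $y$. Consider the closed walk
\[ Q(x,y;x',y')=P_{xy}\cdot(y,y')\cdot P_{x'y'}^{-1}\cdot(x',x),\]
where a step between equal vertices is omitted. Let $\QQ$ be the set of those walks $Q(x,y;x',y')$ whose length is even. It has at most $n^4$ members, each of length at most $2d+2$.

\begin{proposition} \label{proposition determinant}
Let $\alpha$ and $\beta$ be cochains vanishing on every member of $\QQ$. Then $\alpha(A)\beta(B)=\alpha(B)\beta(A)$ for all closed walks $A$ and $B$.
\end{proposition}

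\begin{proof}
Write $\omega=(\alpha,\beta)$, and suppose that $\omega(A)$ and $\omega(B)$ are linearly independent in $\RR^2$. Extend $A$ and $B$ periodically to walks $(a_i)_{i\in\ZZ}$ and $(b_j)_{j\in\ZZ}$, with periods $p=|A|$ and $q=|B|$. Define $u,v\colon\ZZ\to\RR^2$ by $u(0)=v(0)=0$ and
\[ u(i+1)-u(i)=\omega(a_i,a_{i+1}),\qquad v(j+1)-v(j)=\omega(b_j,b_{j+1}).\]
For $(i,j)\in\ZZ^2$, put
\[ \Phi(i,j)=u(i)+\omega(P_{a_ib_j})-v(j),\qquad \varepsilon(i,j)=i+j+|P_{a_ib_j}| \bmod 2.\]

Let $|i-i'|\le1$ and $|j-j'|\le1$, and let $Q=Q(a_i,b_j;a_{i'},b_{j'})$. Then
\begin{align*}
\omega(Q)&=\omega(P_{a_ib_j})+\bigl(v(j')-v(j)\bigr)-\omega(P_{a_{i'}b_{j'}})+\bigl(u(i)-u(i')\bigr)=\Phi(i,j)-\Phi(i',j'),\\
|Q|&=|P_{a_ib_j}|+|j-j'|+|P_{a_{i'}b_{j'}}|+|i-i'|\equiv\varepsilon(i,j)+\varepsilon(i',j')\pmod 2.
\end{align*}
Hence $\varepsilon(i,j)=\varepsilon(i',j')$ implies $Q\in\QQ$, and therefore $\Phi(i,j)=\Phi(i',j')$.

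Triangulate $\RR^2$ by cutting each unit square along its diagonal of slope one, and extend $\Phi$ affinely over each triangle. Two of the three vertices of a triangle have the same value of $\varepsilon$, so they have the same image. Thus the image of the continuous map $\Phi\colon\RR^2\to\RR^2$ is a countable union of segments and points. In particular, $\Phi$ is not surjective.

On the other hand, for all $z\in\RR^2$ we have
\[ \Phi(z+(p,0))=\Phi(z)+\omega(A),\qquad \Phi(z+(0,q))=\Phi(z)-\omega(B).\]
So $\Phi-\Lambda$ is bounded, where $\Lambda$ is the invertible linear map with $\Lambda(p,0)=\omega(A)$ and $\Lambda(0,q)=-\omega(B)$. For any $w\in\RR^2$, the map $z\mapsto z+\Lambda^{-1}(w-\Phi(z))$ has bounded image. By Brouwer's theorem it has a fixed point $z$, and then $\Phi(z)=w$. Hence $\Phi$ is surjective, a contradiction.
\end{proof}

Let $\VV$ be the space of cochains that vanish on the arcs of $T$ and on the members of $\QQ$. A basis of $\VV$ can be computed in polynomial time by Gaussian elimination.

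\begin{corollary} \label{corollary line}
We have $\dim\VV\le1$.
\end{corollary}

\begin{proof}
For $\alpha\in\VV$ we have $\alpha(x,y)=\alpha(Z_{xy})$. So Proposition~\ref{proposition determinant} gives $\alpha(e)\beta(e')=\alpha(e')\beta(e)$ for all $\alpha,\beta\in\VV$ and all arcs $e,e'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem rank}]
Take $d=r-1$. The members of $\QQ$ have even length at most $2r$. Hence the cochain of any group homomorphism $\pi_1^r(G)\to\RR$ lies in $\VV$, and Corollary~\ref{corollary line} gives the first assertion. The second follows because a non-cyclic free group maps onto $\ZZ^2$.
\end{proof}

\section{Equivariant homomorphisms} \label{section equivariant}

Here we prove Theorem~\ref{theorem main}(1). Throughout the section, $m=2k+1$ and $d\le2k-1$.

\subsection{Finding the group homomorphism}

For a homomorphism $f\colon G\to C_m$, let $\tau_f$ be the cochain of $\rho_f$, so that $\tau_f(x,y)=\rho_f(Z_{xy})$. Call $\tau\in\VV$ a \emph{candidate} if $\tau(x,y)=0$ whenever $|Z_{xy}|$ is even, and $\tau(x,y)=\pm1$ whenever $|Z_{xy}|$ is odd.

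\begin{lemma} \label{lemma candidates}
There are at most two candidates, and they can be listed in polynomial time. For every homomorphism $f\colon G\to C_m$, the cochain $\tau_f$ is a candidate.
\end{lemma}

\begin{proof}
If all the walks $Z_{xy}$ are even, then $0$ is the only candidate. Otherwise some coordinate of a candidate must be $\pm1$. By Corollary~\ref{corollary line}, at most two elements of $\VV$ have this property, and we test them.

Since $2d+2\le4k$, the members of $\QQ$ are trivial in $\pi_1^{2k}(G)$. Hence $\tau_f\in\VV$. The integer $m\tau_f(x,y)$ is the displacement of a walk of length $|Z_{xy}|$ in $\LL$. So $\tau_f(x,y)\equiv|Z_{xy}|\pmod2$ and $|\tau_f(x,y)|\le(2d+1)/m<2$.
\end{proof}

\subsection{Finding the lift}

Let $\tilde x\in V(\tG)$ be the end of the lift of $T_x$ that starts at the base vertex of $\tG$. For an arc $(x,y)$, the vertex $\tilde x$ is adjacent to the translate of $\tilde y$ by the class of $Z_{xy}$. Suppose that $\tau_f=\tau$. Then the function $h(x)=\tf(\tilde x)$ satisfies
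\begin{equation} \label{equation height}
|h(y)+m\tau(x,y)-h(x)|=1\qquad\text{for every arc }(x,y),
\end{equation}
and $f=h\bmod m$. We may assume that $0\le h(o)<m$. Conversely, if $\tau$ is a candidate and $h\colon V(G)\to\ZZ$ satisfies \eqref{equation height}, then $h\bmod m$ is a homomorphism from $G$ to $C_m$.

The next lemma is an instance of the usual algorithm for constraints that are closed under minimum (see \cite{JC}).

\begin{lemma} \label{lemma push}
Given a candidate $\tau$, an integer $c$ with $0\le c<m$, and lists $L(x)\subset\ZZ/m$, one can decide in polynomial time whether there is $h\colon V(G)\to\ZZ$ satisfying \eqref{equation height}, $h(o)=c$, and $h(x)\bmod m\in L(x)$ for all $x$.
\end{lemma}

\begin{proof}
Call such a function a solution. Since $\tau$ vanishes on $T$, a solution takes at $x$ a value in
\[ I(x)=\{c-\delta(x),\ c-\delta(x)+2,\ \ldots,\ c+\delta(x)\}.\]
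Let $h$ be any function with $h(x)\in I(x)$ for all $x$. As $\tau(x,y)\equiv\delta(x)+\delta(y)+1\pmod 2$, the number $h(y)+m\tau(x,y)-h(x)$ is odd. It changes sign when the arc is reversed. So, for such $h$, condition \eqref{equation height} is equivalent to
\begin{equation} \label{equation inequality}
h(y)\ge h(x)-1-m\tau(x,y)\qquad\text{for every arc }(x,y).
\end{equation}

Start with $h(x)=c-\delta(x)$. As long as there is a vertex $y$ such that $h(y)\bmod m\notin L(y)$, or such that \eqref{equation inequality} fails for an arc $(x,y)$, increase $h(y)$ by $2$. Stop and reject if $h(y)$ leaves $I(y)$.

We claim that $h\le h^*$ holds throughout, for every solution $h^*$. This is true at the start. If $y$ is raised because of its list, then $h^*(y)\ne h(y)$. If $y$ is raised because of an arc $(x,y)$, then
\[ h^*(y)\ge h^*(x)-1-m\tau(x,y)\ge h(x)-1-m\tau(x,y)>h(y).\]
In both cases $h^*(y)\ge h(y)+2$ by parity, which proves the claim. Hence rejection is correct. If the procedure stops without rejecting, then $h$ is a solution. It makes at most $nd+1$ steps.
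\end{proof}

Trying both candidates and all values of $c$, we obtain the following.

\begin{theorem} \label{theorem cycle}
For graphs of diameter at most $2k-1$, the list $C_{2k+1}$-coloring problem is solvable in time polynomial in $n$ and $k$.
\end{theorem}

\subsection{Proof of Theorem~\ref{theorem main}(1)}

It remains to pass from $H$ to its shortest odd cycle. We use the retraction of a unicyclic covering onto its cycle, as in \cite{TW}.

\begin{proposition} \label{proposition factor}
Let $H\in\HH_k$, and let $G$ have diameter at most $2k-1$. Then $G$ has an $H$-coloring if and only if it has a $C_{2k+1}$-coloring.
\end{proposition}

\begin{proof}
One implication holds because $H$ contains $C_{2k+1}$. For the other, let $f\colon G\to H$ be a homomorphism. We may assume that $G$ is not bipartite.

Take $\rho_f$ and $\tf$ as in Lemma~\ref{lemma lift}. The image of $\rho_f$ is a subgroup of a free group, so it is free. By Theorem~\ref{theorem rank} it is cyclic. It contains an odd element, so it is generated by an odd element $g$. The element $g$ translates a line in the tree $\tH$ by some distance $\ell$. Here $\ell$ is the length of a closed walk of $H$ in the conjugacy class of $g$. So $\ell$ is odd and $\ell\ge2k+1$.

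Identify this line with $\LL$ so that $g$ acts by $i\mapsto i+\ell$. Let $z$ be a vertex of $\tH$, let $i$ be the vertex of the line nearest to $z$, and let $t$ be their distance. Put $R(z)=i$ if $t$ is even, and $R(z)=i+1$ if $t$ is odd. Then $R\colon\tH\to\LL$ is a graph homomorphism with $R(gz)=R(z)+\ell$. Therefore $R\circ\tf$ descends to a homomorphism $G\to C_\ell$. Finally, $C_\ell$ has a homomorphism to $C_{2k+1}$.
\end{proof}

Theorem~\ref{theorem main}(1) follows from Theorem~\ref{theorem cycle} and Proposition~\ref{proposition factor}.

\section{NP-completeness} \label{section hardness}

Let $H\in\HH_k$. The $H$-coloring problem is in NP, and we show that it is NP-hard for graphs of diameter at most $2k+1$. We reduce from not-all-equal $3$-satisfiability, which is NP-complete \cite{Schaefer}. An instance is a set of clauses $(a,b,c)$, each consisting of three literals on distinct variables. A \emph{solution} gives each literal $\lambda$ a sign $y_\lambda\in\{\pm1\}$, so that $y_{\bar\lambda}=-y_\lambda$ and no clause has $y_a=y_b=y_c$.

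\subsection{Construction of the graph}

Let $G_0$ be the following graph. All the paths in it have new interior vertices.
\begin{itemize}
\item There is a vertex $o$. For each literal $\lambda$ there is a vertex $v_\lambda$, joined to $o$ by a path of length $k$, called a \emph{spoke}. The vertices $v_\lambda$ and $v_{\bar\lambda}$ are adjacent.
\item For each clause $\kappa$, each $s\in\{0,1\}$ and each literal $\lambda$ of the instance, there is a vertex $u^{\kappa,s}_\lambda$. It is joined to $v_\lambda$ by a path of length $k$, called an \emph{arm}.
\item The vertices $u^{\kappa,0}_\lambda$ and $u^{\kappa,1}_\mu$ are adjacent for all $\kappa$, $\lambda$ and $\mu$.
\end{itemize}
Let $G$ be obtained from $G_0$ as follows. For each clause $\kappa=(a,b,c)$, identify $u^{\kappa,0}_a$ with $u^{\kappa,0}_{\bar b}$, and identify $u^{\kappa,1}_b$ with $u^{\kappa,1}_{\bar c}$. This creates no loops, and we merge parallel edges. The graph $G$ is constructed in polynomial time.

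\begin{lemma} \label{lemma diameter}
The diameter of $G$ is at most $2k+1$.
\end{lemma}

\begin{proof}
Identifications do not increase distances, so it suffices to consider $G_0$. For each vertex $z$, choose a spoke or an arm containing it. Let $v_{\lambda(z)}$ be the end of this path of the form $v_\lambda$, and let $t(z)$ be the distance from $z$ to $v_{\lambda(z)}$ along the path. For every literal $\mu$ we have
\[ \dist(z,v_\mu)\le2k+1-t(z).\]
Indeed, from a spoke we reach $o$ in $k-t(z)$ steps, and then $v_\mu$ in $k$ steps. From an arm we reach $u^{\kappa,s}_{\lambda(z)}$ in $k-t(z)$ steps, cross to $u^{\kappa,1-s}_\mu$, and then reach $v_\mu$ in $k$ steps.

Given $z$ and $z'$ with $t(z)\ge t(z')$, take $\mu=\lambda(z')$. Then $\dist(z,z')\le2k+1-t(z)+t(z')\le2k+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem main}(2)}

We show that the instance has a solution if and only if $G$ has an $H$-coloring.

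Let $y$ be a solution. We color $G$ by $C_{2k+1}$, which is a subgraph of $H$. On the spoke of $\lambda$, give the color $y_\lambda i$ to the vertex at distance $i$ from $o$. Then $v_\lambda$ and $v_{\bar\lambda}$ receive $k$ and $-k$ in some order, and these are adjacent.

For a clause $\kappa=(a,b,c)$, put $s=0$ if $y_a=y_{\bar b}$. Otherwise $y_b=y_{\bar c}$, and we put $s=1$. Consider the vertex at distance $t$ from $v_\lambda$ along an arm. Give it the color $y_\lambda(k+t)$ if the arm ends at $u^{\kappa,s}_\lambda$, and the color $y_\lambda(k-t)$ if the arm ends at $u^{\kappa,1-s}_\lambda$. Then $u^{\kappa,s}_\lambda$ has the color $2ky_\lambda=-y_\lambda$, and $u^{\kappa,1-s}_\lambda$ has the color $0$. So all edges are preserved. By the choice of $s$, identified vertices receive the same color.

Conversely, let $f\colon G\to H$ be a homomorphism, and put $p=f(o)$. Consider the closed walk that goes from $o$ to $v_\lambda$ along a spoke, crosses to $v_{\bar\lambda}$, and returns along a spoke. Its image $D_\lambda$ is a closed walk of length $2k+1$. This is the odd girth of $H$, so $D_\lambda$ is a directed cycle starting at $p$. We have $D_{\bar\lambda}=D_\lambda^{-1}$. Give a sign to every directed $(2k+1)$-cycle starting at $p$, so that mutually reverse cycles have opposite signs. Let $y_\lambda$ be the sign of $D_\lambda$.

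Suppose that $y_\lambda\ne y_\mu$, and that a vertex $w$ of $H$ is joined to both $f(v_\lambda)$ and $f(v_\mu)$ by walks of length $k$. We claim that $w=p$.

First, the cycles $D_\lambda$ and $D_\mu$ have different first arcs. Otherwise their remaining parts would be two paths of length $2k$ with the same ends. These are homotopic by Lemma~\ref{lemma short}, hence equal, and so $D_\lambda=D_\mu$.

Next, consider the closed walk of length $4k$ that follows $D_\lambda$ to $f(v_\lambda)$, goes to $w$, goes on to $f(v_\mu)$, and returns to $p$ backwards along $D_\mu$. By Lemma~\ref{lemma short}, it lifts to a closed walk in the tree $\tH$. As the first arcs differ, the lifts of $f(v_\lambda)$ and $f(v_\mu)$ are at distance $2k$, and the lift of $p$ is their midpoint. The lift of $w$ is within distance $k$ of both, so it is this midpoint. This proves the claim.

Now suppose that a clause $\kappa=(a,b,c)$ has $y_a=y_b=y_c$. Then $y_a\ne y_{\bar b}$ and $y_b\ne y_{\bar c}$. By the claim, $f$ sends both $u^{\kappa,0}_a=u^{\kappa,0}_{\bar b}$ and $u^{\kappa,1}_b=u^{\kappa,1}_{\bar c}$ to $p$. These two vertices are adjacent and $H$ has no loop, which is a contradiction. So $y$ is a solution. Together with Lemma~\ref{lemma diameter}, this proves Theorem~\ref{theorem main}(2). \qed

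\section{Graphs of diameter two} \label{section two}

In this section $H$ is a fixed square-free graph, and $G$ is a graph with $n\ge2$ vertices and diameter at most two. Vertices of $H$ are called \emph{colors}. If two distinct colors $a$ and $b$ have a common neighbor, then it is unique, and we denote it by $a*b$.

\subsection{Outline of the proof}

We first single out a class of lists, called thin, for which list $H$-coloring is easy. For $H=C_3$ these are the lists with at most two colors. Next we attach to a partial coloring $\sigma$ a number $\varphi(\sigma)\le2^{O(\log^2n)}$. This bound is the only place where the diameter is used. We show that, for every vertex, all colors outside some thin set reduce $\varphi$ by a constant factor. The algorithm either restricts the vertex to this thin set or gives it one of the other colors. The second alternative can occur only $O(\log^2n)$ times along a branch.

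\subsection{Thin lists}

A set of three colors is \emph{spread} if no color is adjacent to all three of them. A set of colors is \emph{thin} if it contains no spread triple. Subsets of thin sets are thin.

\begin{lemma} \label{lemma thin}
If $S$ is thin and $b$ is a color, then either $|N(b)\cap S|\le1$ or $S\subset N(b)$.
\end{lemma}

\begin{proof}
Let $a$ and $a'$ be distinct elements of $N(b)\cap S$, and let $a''$ be another element of $S$. Some color is adjacent to $a$, $a'$ and $a''$. It must be $a*a'=b$.
\end{proof}

Thus thin lists give the $0/1/$all constraints of Cooper, Cohen and Jeavons \cite{CCJ}. We include the short algorithm.

\begin{lemma} \label{lemma thin algorithm}
List $H$-coloring is solvable in polynomial time for instances whose lists are all thin.
\end{lemma}

\begin{proof}
Choose a vertex $x$, and do the following for each $a\in L(x)$. Color $x$ by $a$. Whenever a vertex of color $b$ has an uncolored neighbor $z$ with $|N(b)\cap L(z)|=1$, give $z$ the color in this intersection. The attempt fails if such an intersection is empty, or if two adjacent vertices receive non-adjacent colors.

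Every step is forced. So if all attempts fail, there is no list coloring. Suppose that one attempt ends without failure. By Lemma~\ref{lemma thin}, every uncolored neighbor $z$ of a vertex of color $b$ satisfies $L(z)\subset N(b)$. Hence the colored part is compatible with every list coloring of the remaining vertices. We delete the colored part and repeat.
\end{proof}

\subsection{Free frames}

Let $\sigma\subset V(G)\times V(H)$. We say that $\sigma$ gives $x$ the color $a$ if $(x,a)\in\sigma$. The \emph{closure} $\cl(\sigma)$ is the smallest set containing $\sigma$ that obeys the following rule: if it contains $(x,a)$ and $(y,b)$, where $a\ne b$ and $a*b$ exists, then it contains $(z,a*b)$ for every common neighbor $z$ of $x$ and $y$.

\begin{definition}
The set $\sigma$ is \emph{consistent} if the following hold for all $(x,a),(y,b)\in\cl(\sigma)$.
\begin{enumerate}[(C1)]
\item If $x=y$, then $a=b$.
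\item If $x\sim y$, then $a\sim b$.
\item If $a\ne b$, and $x$ and $y$ have a common neighbor, then $a*b$ exists.
\end{enumerate}
\end{definition}

Consistency can be tested in polynomial time, and subsets of consistent sets are consistent. If $f\colon G\to H$ is a homomorphism, then $\{(x,f(x))\mid x\in V(G)\}$ is its own closure and is consistent.

\begin{definition}
A \emph{frame} is a set of pairs $(x,S)$, where the vertices $x\in V(G)$ are distinct and each $S$ is a spread triple. A \emph{choice} for a frame is a set $\beta$ consisting of one pair $(x,a)$ with $a\in S$ for each member $(x,S)$. The frame is \emph{free over $\sigma$} if $\sigma\cup\beta$ is consistent for every choice $\beta$. Let $\varphi(\sigma)$ be the number of frames that are free over $\sigma$.
\end{definition}

The empty frame is free over every consistent set. So $\varphi(\sigma)\ge1$ when $\sigma$ is consistent.

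\begin{proposition} \label{proposition frame}
A frame that is free over some set has at most $1+\log_2n$ members.
\end{proposition}

\begin{proof}
Let the members be $(x_0,S_0),\ldots,(x_\ell,S_\ell)$. Call $\beta$ a \emph{$j$-choice} if it is a choice for the members with indices $0,\ldots,j$. Every $j$-choice is consistent. We construct $2^\ell$ distinct vertices of $G$, using the following observation.

\smallskip
\noindent$(*)$ \emph{Let $1\le j\le\ell$, let $\beta$ be a $(j-1)$-choice, and suppose that $\cl(\beta)$ gives a vertex $z$ the color $a$. Then $z$ and $x_j$ have a common neighbor. For every $b\in S_j\setminus\{a\}$, the color $a*b$ exists, and the closure of $\beta\cup\{(x_j,b)\}$ gives this color to every common neighbor of $z$ and $x_j$.}
\smallskip

Indeed, $S_j$ contains a color different from $a$, so $z\ne x_j$ by (C1). Being spread, $S_j$ also contains a color not adjacent to $a$, so $z\not\sim x_j$ by (C2). As the diameter is at most two, $z$ and $x_j$ have a common neighbor. The rest follows from (C3) and the closure rule.

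We define a vertex $z_J$ for each $J\subset\{1,\ldots,\ell\}$. Put $z_\emptyset=x_0$. For $J\ne\emptyset$ with largest element $j$, let $z_J$ be a common neighbor of $z_{J\setminus\{j\}}$ and $x_j$. By $(*)$ and induction, such a vertex exists and is colored by the closure of some $j$-choice.

Let $J\ne J'$, and write $J_j=J\cap\{1,\ldots,j\}$ and $J'_j=J'\cap\{1,\ldots,j\}$. By induction on $j$, we construct a $j$-choice whose closure colors $z_{J_j}$ and $z_{J'_j}$, with different colors if $J_j\ne J'_j$. For $j=0$ any choice will do. Let $j\ge1$, and let $a$ and $a'$ be the colors already given to $z_{J_{j-1}}$ and $z_{J'_{j-1}}$. We select the color $b\in S_j$ of $x_j$ as follows.
\begin{itemize}
\item Suppose that $j$ lies in neither $J$ nor $J'$. Take any $b$.
\item Suppose that $j$ lies in exactly one of them, say in $J$. We need $b\ne a$ with $a*b\ne a'$. If there were no such $b$, then $a'$ would be adjacent to $a$ and to all of $S_j\setminus\{a\}$. This is impossible, since $S_j$ is spread.
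\item Suppose that $j$ lies in both and $J_{j-1}=J'_{j-1}$. Take any $b\ne a$.
\item Suppose that $j$ lies in both and $J_{j-1}\ne J'_{j-1}$, so that $a\ne a'$. We need $b\notin\{a,a'\}$ with $a*b\ne a'*b$. If $a$ and $a'$ have no common neighbor, any $b\in S_j\setminus\{a,a'\}$ will do. Otherwise, take $b\in S_j$ not adjacent to $a*a'$. Then $b\notin\{a,a'\}$. If $a*b=a'*b$, then this color equals $a*a'$ and is adjacent to $b$, a contradiction.
\end{itemize}
By $(*)$, the resulting $j$-choice has the required property. For $j=\ell$, we obtain a consistent set whose closure gives $z_J$ and $z_{J'}$ different colors. So $z_J\ne z_{J'}$ by (C1), and hence $2^\ell\le n$.
\end{proof}

\begin{corollary} \label{corollary potential}
For every $\sigma$ we have
\[ \varphi(\sigma)\le M:=\bigl(1+n|V(H)|^3\bigr)^{1+\log_2n},\]
and $\varphi(\sigma)$ can be computed in time $2^{O(\log^2n)}$.
\end{corollary}

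\begin{proof}
There are at most $M$ frames with at most $1+\log_2n$ members. Each of them has at most $3^{1+\log_2n}$ choices, and we test all of these.
\end{proof}

For a consistent set $\sigma$ and a vertex $x$ of $G$, put
\[ K(\sigma,x)=\bigl\{a\in V(H)\bigm|\varphi(\sigma\cup\{(x,a)\})>\tfrac23\varphi(\sigma)\bigr\}.\]

\begin{lemma} \label{lemma heavy}
The set $K(\sigma,x)$ is thin.
\end{lemma}

\begin{proof}
Let $S$ be a spread triple. It suffices to show that
\begin{equation} \label{equation potential}
\sum_{a\in S}\varphi(\sigma\cup\{(x,a)\})\le2\varphi(\sigma).
\end{equation}
Let $\varphi_0$ be the number of frames free over $\sigma$ that do not involve $x$, and let $\varphi_1$ be the number of those that do.

A frame $F$ that is free over $\sigma\cup\{(x,a)\}$ is free over $\sigma$. It does not involve $x$, for otherwise some choice would give $x$ a color other than $a$. If $F$ is counted for all three $a\in S$, then $F\cup\{(x,S)\}$ is free over $\sigma$. So at most $\varphi_1$ frames are counted three times in \eqref{equation potential}, and all others are counted at most twice. The sum is therefore at most $2\varphi_0+\varphi_1\le2\varphi(\sigma)$.
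\end{proof}

\subsection{Proof of Theorem~\ref{theorem two}}

Enumerate the vertices of $G$ as $x_1,\ldots,x_n$. We describe a recursive procedure with arguments $(i,\sigma,L)$, in which the lists of $x_1,\ldots,x_{i-1}$ are thin. It is first called with $i=1$, $\sigma=\emptyset$, and the input lists.

If $\sigma$ is not consistent, the procedure rejects. If $\sigma$ is consistent and $i=n+1$, it answers by Lemma~\ref{lemma thin algorithm}. Otherwise it computes $K=K(\sigma,x_i)$ and makes the following calls.
\begin{enumerate}[(a)]
\item One call $(i+1,\sigma,L')$, where $L'$ is obtained by replacing $L(x_i)$ with $L(x_i)\cap K$.
\item For each $a\in L(x_i)\setminus K$, one call $(i+1,\sigma\cup\{(x_i,a)\},L')$, where $L'$ is obtained by replacing $L(x_i)$ with $\{a\}$.
\end{enumerate}
The new list of $x_i$ is thin in both cases, by Lemma~\ref{lemma heavy} in case (a). The procedure accepts if one of these calls accepts.

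Lists only shrink, so if the procedure accepts, then the input has a list coloring. Conversely, let $f$ be a list coloring. At each stage, follow the call in which $f(x_i)$ remains in the list of $x_i$. Along this branch, $\sigma$ consists of pairs $(x,f(x))$ and is therefore consistent. So the branch reaches $i=n+1$ and accepts.

It remains to estimate the time. A call of type (a) does not change $\sigma$, and a call of type (b) multiplies $\varphi(\sigma)$ by at most $2/3$. We have $\varphi(\emptyset)\le M$, and a branch ends when $\varphi(\sigma)=0$. Hence a branch contains at most
\[ D=1+\log_{3/2}M=O(\log^2n)\]
calls of type (b), so that $|\sigma|\le D$. A call is determined by $i$ and $\sigma$, because $\sigma$ records the calls of type (b) leading to it. So the number of calls is at most
\[ (n+1)\bigl(1+n|V(H)|\bigr)^{D}=2^{O(\log^3n)}.\]
By Corollary~\ref{corollary potential}, each call takes time $2^{O(\log^2n)}$, apart from its recursive calls. This proves Theorem~\ref{theorem two}. \qed

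\end{document}
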